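\documentclass[11pt]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm, mathrsfs}
\usepackage{hyperref}

\newcommand{\intHom}{R\mathscr{H}\!om}
\newcommand{\RHom}{R\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\BB}{\mathcal B}
\newcommand{\mot}{\mathrm{mot}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\AS}{\mathrm{AS}}
\newcommand{\Lie}{\mathrm{Lie}\,}
\newcommand{\Marc}{\mathcal M_{\mathrm{arc}}}
\newcommand{\Deff}{\mathcal D_{\mathrm{mot}}^{\mathrm{eff}}}
\newcommand{\tube}[1]{\mathopen{]}#1\mathclose{[}}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
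\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{The $p$-adic dual of a Berkovich motive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} For $\ell$ different from the residue characteristic $p$, the $\ell$-adic realization of a compact effective Berkovich motive is its dual with values in the arc-sheaf $\Q_\ell$. We prove that the same formula is correct for $\ell=p$, although $p$ acts invertibly on all motives. The $\Q_p$-dual is a complex of Banach--Colmez spaces, and the corresponding perfect complex on the Fargues--Fontaine curve recovers de Rham and crystalline cohomology. Similarly, de Rham cohomology is the dual of the motive with values in the structure sheaf, over $\mathbb C_p$ as over $\mathbb C$. In particular, rational crystalline cohomology, with all of its slopes, can be read off from cohomology with constant coefficients.
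\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper starts from an asymmetry between the primes $\ell\neq p$ and $\ell=p$ in Scholze's theory of Berkovich motives \cite{BM}.

Let $C$ be an algebraically closed nonarchimedean Banach field whose residue field $k$ has characteristic $p>0$. An effective motive $M\in\Deff(C)$ is a complex of abelian sheaves for the arc-topology which is finitary and ball-invariant. It can therefore be mapped into any other arc-sheaf. For $\ell\neq p$ and compact $M$, the $\ell$-adic realization is simply $\intHom(M,\Q_\ell)$, where $\Q_\ell$ is the sheaf of continuous $\Q_\ell$-valued functions. For $\ell=p$ this recipe looks hopeless. Indeed, $p$ is invertible on $M$, so that
\[
\intHom(M,\Z/p^n)=0,\qquad \intHom(M,\Z_p)=0.
\]

Accordingly, the known $p$-adic realizations are built from differential forms or de Rham stacks. For rigid-analytic motives there are the overconvergent realization of Vezzani \cite{Vezzani} and its extension to the Fargues--Fontaine curve by Le Bras--Vezzani \cite{LBV}. For Berkovich motives one must also establish arc-descent. Aoki \cite{Aoki} obtains a realization in this setting by proving a universal property of Berkovich $2$-motives and applying it to the Hyodo--Kato stack of \cite{ABLBRCS}.

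Our purpose is to show that the naive recipe does work at $p$, provided that one maps directly into $\Q_p$. We begin with the analogous statement for the structure sheaf $\OO$ of the arc-site, whose value on a perfectoid ring $A$ is $A$.

\begin{theorem}\label{thm:introdR} Assume that $C$ has characteristic $0$. For any separated smooth $C$-analytic space $V$ without boundary, there is a natural isomorphism
\[
\RHom(\Z_\mot[V],\OO)\cong R\Gamma_\dR(V/C).
\]
\end{theorem}

This formula also holds over $\mathbb C$. There $\Z_\mot[V]$ is the singular chain complex and $\OO$ is the sheaf of continuous functions, so it amounts to de Rham's theorem. In both cases, the left-hand side involves neither differential forms nor nilpotent thickenings.

For a perfectoid algebra $R$ over the tilt $C^\flat$, let $X_R$ be its Fargues--Fontaine curve, and put $X=X_{C^\flat}$. A perfect complex $\mathcal F$ on $X$ defines a complex of Banach--Colmez spaces
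\[
\mathcal{BC}(\mathcal F): R\mapsto R\Gamma(X_R,\mathcal F).
\]
As a functor to complexes of v-sheaves of $\Q_p$-modules, $\mathcal{BC}$ is fully faithful, by Le Bras \cite{LeBras} and Ansch\"utz--Le Bras \cite[\S 3]{ALB}. Fix a splitting $k\to C^\flat$ and let $K_0=W(k)[\tfrac 1p]$. An isocrystal $D$ over $k$ then gives a vector bundle $\mathcal E(D)$ on $X$. A smooth projective $k$-variety $Y$ gives isocrystals $H^i_\cris(Y)=H^i_\cris(Y/W(k))[\tfrac 1p]$, and a motive
\[
M(Y)=\Z_\mot[Y_{C^\flat}]\in\Deff(C^\flat)\cong\Deff(C).
\]
Here is our main result.

\begin{theorem}\label{thm:intromain} There is an exact symmetric monoidal functor
\[
\HH: (\mathcal D_\mot(C)^\omega)^{\mathrm{op}}\to \mathrm{Perf}(X)
\]
with the following properties.
\begin{enumerate}
\item[{\rm (i)}] If $M\in \mathcal D_\mot(C)^\omega$ is effective, there is a natural isomorphism
\[
\intHom(M,\Q_p)\cong \mathcal{BC}(\HH(M)).
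\]
\item[{\rm (ii)}] If moreover $C$ has characteristic $0$, the fibre of $\HH(M)$ at the point of $X$ defined by $C$ is $\RHom(M,\OO)$. For the motive of a smooth proper analytic space $V$, this fibre is $R\Gamma_\dR(V/C)$.
\item[{\rm (iii)}] If $Y$ is smooth projective over $k$, the cohomology sheaves of $\HH(M(Y))$ are the vector bundles $\mathcal E(H^i_\cris(Y))$, naturally in $Y$.
\end{enumerate}
\end{theorem}

As the $\Z_p$-dual vanishes, one may replace $\Q_p$ in (i) by the discrete sheaf $\Q_p/\Z_p$. The theorem has a consequence that can be stated without motives.

\begin{definition}\label{def:reduction} For a projective $k$-variety $Y$, let $\overline Y$ be the arc-sheaf over $C$ associated with the functor $B\mapsto Y(B_{\leq 1}/B_{<1})$ on perfectoid $C$-algebras.
\end{definition}

\begin{corollary}\label{cor:introcris} If $Y$ is smooth projective, the pushforward of $\Q_p$ along $\overline Y\to\Marc(C)$ is $\mathcal{BC}(\HH(M(Y)))$. In particular, there are exact sequences
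\[
0\to H^1(X,\mathcal E(H^{i-1}_\cris(Y)))\to H^i(\overline Y,\Q_p)\to H^0(X,\mathcal E(H^i_\cris(Y)))\to 0.
\]
\end{corollary}

The term on the right is $H^i_{\text{\'et}}(Y,\Q_p)$, which sees only slope $0$. All the other slopes appear in the term on the left. For instance, $H^3(\overline{\mathbb P^1},\Q_p)=H^1(X,\OO_X(-1))$.

Neither $\Q_p$ nor $\OO$ is ball-invariant. The reason behind our results is that finitary sheaves cannot detect this failure. Let $L_{\mathbb B}$ be the functor which makes a finitary sheaf ball-invariant.

\begin{theorem}\label{thm:introball} Let $S$ be a small arc-stack on which $|p|<1$. For any finitary complex $N$ over $S$, the map
\[
\intHom(L_{\mathbb B}N,\Q_p)\to\intHom(N,\Q_p)
\]
is an isomorphism. If $p$ is invertible on $S$, the same is true for $\OO$.
\end{theorem}

To prove this, we consider the universal finitary complex $F^\fin$ mapping to a given complex $F$. On a smooth space $V$, it is computed by Alexander--Spanier cochains, i.e.~by germs of sections of $F$ along the diagonals of the powers $V^{m+1}$. The Hodge--Tate cohomology of $\OO$ cancels out in this complex. What remains is the overconvergent \v{C}ech--Alexander complex, and hence the de Rham complex. The cancellation comes from the cosimplicial homotopy used by Bhatt--de Jong \cite{BdJ} to compare crystalline and de Rham cohomology. We apply it twice, once to Kummer classes and once to differentials.

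As an illustration, Riemann's description $G=\Lie G/H_1(G,\Z)$ of a complex abelian variety acquires a literal $p$-adic analogue.

\begin{theorem}\label{thm:introriemann} Assume that $C$ has characteristic $0$. There is a functor $G\mapsto h_1(G)$ from abelian varieties to $\Deff(C)$ with $\mathrm{Hom}(h_1(G),\OO)=H^1_\dR(G)$, such that the Hodge filtration gives a cofibre sequence
\[
h_1(G)\to \Lie G\otimes_C\OO\to G[\tfrac 1p].
\]
Moreover, $\mathrm{Hom}(G,G')[\tfrac 1p]$ is the group of those maps $h_1(G)\to h_1(G')$ that respect the Hodge filtrations.
\end{theorem}

In the case of good reduction, the last assertion is a form of a classical lifting criterion, cf.~\cite[\S 3]{BO}.

\begin{remark} The cohomology theories that occur here are known, and so is arc-descent for analytic de Rham cohomology \cite{ABLBRCS}. What is new is that they are represented on motives by $\Q_p$ and $\OO$. The closest precedent known to us is the computation of Ext-groups between Banach--Colmez spaces in \cite{LeBras}, \cite{ALB}. Sheaves such as $\overline Y$ have been used by Heuer \cite{Heuer}. We do not compare $\HH$ with the functor of \cite{LBV} beyond parts (ii) and (iii) of Theorem~\ref{thm:intromain}.

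Our results give one formula for the realizations at all primes, but they fall short of the central problem about these realizations. We do not prove that individual cohomology groups are independent of $\ell$, and we prove no new case of the weight-monodromy conjecture.
\end{remark}

\section{Finitary approximation}

We follow the notation of \cite{BM}, and fix a sufficiently large cutoff cardinal, so that our categories of sheaves are presentable. Gradings are cohomological, and $F(V)$ denotes the derived sections of an arc-sheaf $F$. We will use the following facts.
\begin{enumerate}
\item[{\rm (F1)}] A functor on strictly totally disconnected rings that commutes with finite products and filtered colimits is a (finitary) arc-sheaf. Finitary complexes are stable under colimits, truncations, tensor products and pullbacks. The free abelian sheaf on a finitary sheaf of sets is finitary. See \cite[Theorem 4.1, Propositions 4.12, 4.13, 4.24]{BM}.
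\item[{\rm (F2)}] A bounded below finitary complex over an analytic base commutes with all filtered colimits of Banach rings \cite[Remark 4.11]{BM}.
\item[{\rm (F3)}] A finitary complex $F$ is ball-invariant if $F(C')\cong F(C'\langle T\rangle_1)$ for all non-discrete algebraically closed Banach fields $C'$ over the base. The inclusion of effective motives into finitary complexes has a left adjoint $L_{\mathbb B}$ compatible with pullback, and $M\otimes_\mot N=L_{\mathbb B}(M\otimes N)$. See \cite[Corollary 5.4, Propositions 5.6, 5.8]{BM}.
\end{enumerate}

\begin{definition} A perfectoid Banach ring is a uniform Banach ring $A$ that is a perfectoid Tate ring, and has a unit $\varpi$ with compatible $p$-power roots such that $|\varpi|$ is a constant less than $1$ on $\mathcal M(A)$.
\end{definition}

The condition on $\varpi$ ensures that $\mathcal M(A)$ is the set of rank $1$ points of $\mathrm{Spa}(A,A^\circ)$. Every small arc-stack on which $|p|<1$ is covered by such rings. Fix one of them, $A$. Perfectoid $A$-algebras form a basis of the arc-site over $A$, stable under pushouts. Tilting identifies the arc-sites over $A$ and $A^\flat$, as well as the finitary sheaves and the motives on them \cite[Propositions 6.8, 9.7]{BM}.

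\begin{lemma}\label{lem:acyclic} For any perfectoid $A$-algebra $B$, one has $R\Gamma(\Marc(B),\OO)=B$.
\end{lemma}

\begin{proof} It is enough to show that the augmented \v{C}ech complex of an arc-cover $B\to B'$ of perfectoid rings is exact. Let $B'^+$ be the smallest ring of integral elements containing the image of $B^\circ$. The map $\mathrm{Spa}(B',B'^+)\to\mathrm{Spa}(B,B^\circ)$ hits all rank $1$ points, and by the choice of $B'^+$ also their specializations. Hence it is a v-cover, and \cite[Theorem 8.7, Proposition 8.8]{ECoD} applies.
\end{proof}

\subsection{Manifolds} We will need two kinds of smooth spaces.

\begin{definition} A manifold over $A$ is an open subset of a product of affine and projective Berkovich spaces over $A$. If $A$ is an algebraically closed field, we also allow all separated smooth analytic spaces without boundary.
\end{definition}

A manifold $V$ defines an arc-sheaf, a locally compact Hausdorff space $|V|$, and an adic space $V^{\mathrm{ad}}$ over $\mathrm{Spa}(A,A^\circ)$. Passage to rank $1$ generizations is a continuous map $q: V^{\mathrm{ad}}\to |V|$. Morphisms of manifolds are analytic maps over $A$.

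\begin{lemma}\label{lem:retract} Every point of a manifold has an open neighborhood that is a retract of an open subset of some $\mathbb A^n_A$.
\end{lemma}

\begin{proof} Only the case of a smooth space over a field needs an argument. Near the given point it is \'etale over $\mathbb A^n$. By \cite[Theorem 3.4.1]{BerkovichEtale}, its germ is then that of a hypersurface $f(x,y)=0$ in $\mathbb A^n\times\mathbb A^1$, at a point where $\partial f/\partial y\neq 0$. On a small open neighborhood $W$ of this point in $\mathbb A^{n+1}$, Newton's iteration in $y$ converges to an analytic map $\rho$ to the hypersurface, which is the identity on $V'=W\cap\{f=0\}$. Thus $V'$ is a retract of $\rho^{-1}(V')$.
\end{proof}

By \cite[Proposition 5.12]{BM} and gluing, the functor $F\mapsto F(V)$ on $\Deff(A)$ is corepresented by a motive $\Z_\mot[V]$.

\begin{lemma}\label{lem:quotient} Let $V$ be a manifold and $E\subset V\times V$ an open equivalence relation. Then $V/E$ is finitary.
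\end{lemma}

\begin{proof} The functor $B\mapsto V(B)/E(B)$ on strictly totally disconnected $A$-algebras commutes with finite products. By (F1), it suffices to show that it commutes with a filtered colimit $B=\colim_i B_i$. Open immersions are finitary \cite[Lemma 4.23]{BM}. Therefore two $B_i$-points that become equivalent over $B$ are equivalent at a finite stage.

Now let $x\in V(B)$. We may decompose $B$, and $B_i$ for large $i$, into finitely many factors. This reduces us to the case that there is a retraction $\rho: U\to V$ with $U\subset\mathbb A^n_A$ open. Consider the locus of $y\in\mathbb A^n_B$ where $x+y\in U$ and $(x,\rho(x+y))\in E$. It is an open neighborhood of the zero section, so by compactness it contains a polydisc of positive radius. By density, we can choose $y$ in this polydisc such that $x+y$ comes from $B_i^n$. After increasing $i$ it comes from $U(B_i)$, and its image under $\rho$ is equivalent to $x$.
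\end{proof}

\subsection{Alexander--Spanier cochains} The inclusion of finitary complexes into all complexes of arc-sheaves over $A$ preserves colimits, so it has a right adjoint.

\begin{definition} We denote this right adjoint by $F\mapsto F^\fin$, and call $F^\fin\to F$ the finitary approximation of $F$.
\end{definition}

Thus $\RHom(N,F^\fin)=\RHom(N,F)$ for finitary $N$. As finitary complexes are stable under truncations, $F\mapsto F^\fin$ preserves $\mathcal D^{\geq 0}$.

Let $F$ be bounded below. For a manifold $V$, let $F_V$ be the complex of sheaves $U\mapsto F(U)$ on $|V|$. The powers $V^{m+1}$ form a simplicial manifold, whose structure maps are compatible with the diagonals $\delta: V\to V^{m+1}$. Define
\[
\AS_V(F)=\mathrm{Tot}\big([m]\mapsto \delta^{-1}F_{V^{m+1}}\big).
\]
This complex of sheaves on $|V|$ is functorial in $F$ and $V$, and it projects to the term $F_V$ with $m=0$. All terms have a common lower bound. Hence the totalization commutes with filtered colimits, and in particular with stalks.

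\begin{theorem}\label{thm:AS} For every bounded below $F$ and every manifold $V$, the maps
\[
(F^\fin)_V\leftarrow \AS_V(F^\fin)\to \AS_V(F)
\]
are isomorphisms.
\end{theorem}

\begin{proof} The stalks at $x\in |V|$ are functors of the germ $(V,x)$. By Lemma~\ref{lem:retract}, we may assume that $V$ is open in $\mathbb A^n_A$. By (F2), the stalk of $\delta^{-1}(F^\fin)_{V^{m+1}}$ at $x$ is the value of $F^\fin$ on the completed residue field $K(\delta(x))=K(x)$. So this cosimplicial object is constant, and the left map is an isomorphism.

Let $D_j\subset\mathbb A^n_A$ be the open polydisc of radius $|\varpi|^j$, an open subgroup. The point $x$ has a basis of bounded open neighborhoods $U$ defined by finitely many inequalities $|f|<c$ or $|f|>c$, for polynomials $f$ and real numbers $c>0$. By the ultrametric inequality, each such $U$ is stable under translation by $D_j$ for large $j$. The \v{C}ech nerve of $U\to U/D_j$ has the terms
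\[
\{(x_0,\ldots,x_m)\in U^{m+1}\mid x_i-x_0\in D_j\}\cong U\times D_j^m.
\]
As $U$ and $j$ vary, these open sets have compact closures whose intersection is $\{\delta(x)\}$. Hence they form a basis of neighborhoods of $\delta(x)$, and
\[
\AS_V(F)_x=\colim_{U,j}F(U/D_j).
\]
The same formula holds for $F^\fin$. But $\Z[U/D_j]$ is finitary by Lemma~\ref{lem:quotient}, so $F^\fin(U/D_j)=F(U/D_j)$.
\end{proof}

\begin{remark}\label{rem:cech} If $E$ is an open equivalence relation on $V$, the composite
\[
F(V/E)=F^\fin(V/E)\to F^\fin(V)\cong R\Gamma(|V|,\AS_V(F))
\]
sends a \v{C}ech cochain for $V\to V/E$ to its germ along the diagonal. Indeed, both maps are natural in $F$, so it suffices to compare them for $F^\fin$. There one can check after projecting to $m=0$.
\end{remark}

\section{De Rham cohomology}

In this section, $A$ is a perfectoid Banach ring that admits a continuous map from $\Q_p^\cyc$, the completion of $\Q_p(\mu_{p^\infty})$.

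For a manifold $V$, let $\Omega^j_V=q_\ast\Omega^j_{V^{\mathrm{ad}}/A}$ be the sheaf of analytic $j$-forms on $|V|$. Rational affinoid subsets of affine space are sousperfectoid, so they are acyclic for the structure sheaf \cite[Theorem 5.2.6, \S 6.3]{Berkeley}. They are cofinal among the neighborhoods of any point, so $R^iq_\ast\Omega^j_{V^{\mathrm{ad}}/A}=0$ for $i>0$. In particular,
\[
R\Gamma_\dR(V/A)=R\Gamma(|V|,\Omega_V^\bullet)
\]
is the de Rham cohomology of $V^{\mathrm{ad}}$.

The sheaf $\Omega^0_V$ of analytic functions maps to the complex $\OO_V$, but the latter has higher cohomology. We recall the standard computation, cf.~\cite[Lemma 5.5]{ScholzeHodge}. Fix a generator of $\Z_p(1)$. The $p$-power roots of an invertible function $x$ form a $\Z_p$-torsor, which defines a Kummer class $\kappa(x)\in H^1(-,\OO)$.

\begin{lemma}\label{lem:toric} Let $B$ be a rational localization of $A\langle x_1^{\pm1},\ldots,x_N^{\pm1}\rangle$. Then $H^\ast(\Marc(B),\OO)$ is the exterior algebra over $B$ on $\kappa(x_1),\ldots,\kappa(x_N)$.
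\end{lemma}

\begin{proof} Adjoining all $p$-power roots of the $x_a$ gives a $\Z_p^N$-torsor over $\Marc(B)$, represented by the perfectoid ring
\[
B_\infty=\widehat{\bigoplus}_{\alpha}\,B\,x^\alpha,\qquad \alpha\in(\Z[\tfrac 1p]\cap[0,1))^N.
\]
By Lemma~\ref{lem:acyclic}, we must compute the continuous cohomology of $\Z_p^N$ acting on $B_\infty$. If $\alpha_a\neq 0$, the $a$-th generator $\gamma_a$ acts on $Bx^\alpha$ through a $p$-power root of unity $\zeta\neq 1$. As $\zeta-1$ divides $p$, the inverses of $\gamma_a-1$ on these summands are uniformly bounded. Sorting the nonzero $\alpha$ by their first nonzero entry, we see that they contribute nothing. The summand $B$ has trivial action and gives the exterior algebra.
\end{proof}

Let $\AS_V(\Omega^0)$ and $\AS_V(\Omega^\bullet)$ be the totalizations of $\delta^{-1}\Omega^0_{V^{m+1}}$ and $\delta^{-1}\Omega^\bullet_{V^{m+1}}$.

\begin{theorem}\label{thm:comparison} For every manifold $V$ over $A$, the maps
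\[
\AS_V(\OO)\leftarrow\AS_V(\Omega^0)\leftarrow\AS_V(\Omega^\bullet)\to\Omega_V^\bullet
\]
are isomorphisms. Consequently, there is an $A$-linear isomorphism
\[
\OO^\fin(V)\cong R\Gamma_\dR(V/A),
\]
natural in $V$ and in $A$.
\end{theorem}

\begin{proof} We check this on the stalk at $x$, and may again assume that $V$ is open in $\mathbb A^n_A$. After a change of coordinates $x_a\mapsto 1+p^sx_a$ and shrinking $V$, we have $|x_a-1|<1$ on $V$. Let $\Omega^\bullet_m$ be the stalk of $\Omega^\bullet_{V^{m+1}}$ at $\delta(x)$, and let $x_{i,a}$, for $0\leq i\leq m$ and $1\leq a\leq n$, be the coordinates of $V^{m+1}$.

Let $L^m$ be the $\Q$-vector space with basis $e_{i,a}$. These spaces form a cosimplicial vector space, in which $\theta:[m]\to[m']$ sends $e_{i,a}$ to $e_{\theta(i),a}$. For $\alpha:[m]\to[1]$, put $h_\alpha(e_{i,a})=\alpha(i)e_{i,a}$. Then $\theta h_{\alpha\circ\theta}=h_\alpha\theta$ whenever this makes sense. The maps $\mathrm{id}\otimes\bigwedge^jh_\alpha$ therefore form a cosimplicial homotopy, and for $j>0$ it connects zero to the identity. Thus
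\begin{equation}\label{eq:contractible}
\mathrm{Tot}\big([m]\mapsto\Omega^0_m\otimes_\Q\textstyle\bigwedge^jL^m\big)=0\qquad\text{for }j>0.
\end{equation}

By Lemma~\ref{lem:toric}, the stalk of $\OO_{V^{m+1}}$ at $\delta(x)$ has $j$-th cohomology $\Omega_m^0\otimes\bigwedge^jL^m$, via $e_{i,a}\mapsto\kappa(x_{i,a})$. This identification is cosimplicial, as the structure maps pull back coordinates to coordinates. By \eqref{eq:contractible}, only the row $j=0$ survives in the first quadrant spectral sequence of the totalization. This proves that the first map is an isomorphism. The second map is an isomorphism for the same reason, now using $e_{i,a}\mapsto dx_{i,a}$ to identify $\Omega_m^0\otimes\bigwedge^jL^m$ with $\Omega^j_m$.

For the third map, write $\Omega^\bullet_m$ as the colimit of the de Rham complexes of
\[
W\times\{|x_{i,a}-x_{0,a}|\leq|\varpi|^s\},
\]
where $W$ runs over affinoid neighborhoods of $x$ and $s\to\infty$. The norm $|1/d|_A$ grows at most polynomially in the integer $d$. Hence termwise integration in the variables $x_{i,a}-x_{0,a}$ converges after increasing $s$. It follows that restriction to the diagonal $\Omega^\bullet_m\to\Omega^\bullet_0$ is a quasi-isomorphism. So all structure maps of $[m]\mapsto\Omega^\bullet_m$ are quasi-isomorphisms, and the totalization is $\Omega^\bullet_0$.

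The final statement now follows from Theorem~\ref{thm:AS}. Naturality in $A$ means the following. For a map $A\to A'$, the pullback of $\OO^\fin$ is finitary and maps to $\OO$, so it maps canonically to the finitary approximation formed over $A'$. All of our comparison maps commute with these transition maps. Note that their definition does not involve the chosen roots of unity.
\end{proof}

\begin{theorem}\label{thm:motive} The complex $\OO^\fin$ is ball-invariant, and hence lies in $\Deff(A)$.
\end{theorem}

\begin{proof} Let $C'$ be an algebraically closed Banach field over $A$. By (F3), we have to compare the values on $C'$ and on $C'\langle T\rangle_1$. Each finite tuple of elements of $C'$ defines a point $z$ of some $\mathbb A^n_A$, and $C'$ is the filtered colimit of the subfields $K(z)$. As $\OO^\fin$ is bounded below, (F2) allows us to replace $C'$ by $K(z)$.

The compact subset $\{z\}\times\mathbb B$ of $\mathbb A^{n+1}_A$ has a basis of affinoid neighborhoods $W\times\{|T|\leq r\}$. Here $W$ is an affinoid neighborhood of $z$, and $r=|\varpi|^{-1/p^s}$ decreases to $1$. By (F2) and Theorem~\ref{thm:comparison}, the map in question is
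\[
\colim_W\Omega^\bullet(W)\to\colim_{W,r}\Omega^\bullet(W\times\{|T|\leq r\}).
\]
This is a quasi-isomorphism, because integration in $T$ converges after decreasing $r$.
\end{proof}

\begin{corollary}\label{cor:dR} For every finitary $N$ and every manifold $V$ over $A$, one has
\[
\RHom(L_{\mathbb B}N,\OO)\cong\RHom(N,\OO),\qquad \RHom(\Z_\mot[V],\OO)\cong R\Gamma_\dR(V/A).
\]
\end{corollary}

\begin{proof} All the sources are finitary, so we may replace $\OO$ by the motive $\OO^\fin$. Now use the universal properties of $L_{\mathbb B}N$ and $\Z_\mot[V]$, and Theorem~\ref{thm:comparison}.
\end{proof}

This proves Theorem~\ref{thm:introdR}. It also proves Theorem~\ref{thm:introball} for $\OO$, as that statement is arc-local on the base.

\section{Crystalline cohomology}

We return to the field $C$ and the splitting $k\to C^\flat$. Let $A$ be any perfectoid Banach ring with a map $C^\flat\to A^\flat$. Through Fontaine's map $\theta$, the ring $A_{\leq 1}$ is a $W(k)$-algebra. The quotient $B_{\leq1}/B_{<1}$ is unchanged by tilting, so the pullback $\overline Y_A$ of $\overline Y$ is again given by the formula of Definition~\ref{def:reduction}, now on perfectoid $A$-algebras $B$.

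Let $Y$ be smooth and projective over $k$. Embed it into a product $P$ of projective spaces, and let $\tube Y_A\subset P_A$ be its tube, the open subset of points whose reduction lies in $Y$.

\begin{lemma}\label{lem:tube} The sheaf $\overline Y_A$ is finitary. For every $F\in\Deff(A)$, the reduction maps induce isomorphisms
\[
F(Y_{A^\flat})\xleftarrow{\sim}F(\overline Y_A)\xrightarrow{\sim}F(\tube Y_A).
\]
In particular, $M(Y)\cong L_{\mathbb B}\Z[\overline Y]$.
\end{lemma}

\begin{proof} The closed unit polydiscs in the standard charts form an arc-cover of $P_A$, so $P_A$ is the sheafification of $B\mapsto P(B_{\leq1})$. Also, a cover of $\mathrm{Spec}(B_{\leq1}/B_{<1})$ by finitely many sets $\{g\neq0\}$ gives rise to an arc-cover of $B$ by the loci $\{|g|=1\}$. We may therefore argue in affine charts.

In such a chart, every point over $B_{\leq1}/B_{<1}$ lifts to $B_{\leq1}$, and the lifts form an open unit polydisc. By uniformity, the reduction lies in $Y$ if and only if the lift lies in the tube. Thus $\overline Y_A$ is the quotient of $\tube Y_A$ by the open equivalence relation of having the same reduction, and it is finitary by Lemma~\ref{lem:quotient}. We also see that $\tube Y_A\to\overline Y_A$ is, locally on the target, the projection from an open polydisc.

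The same holds for $Y_{A^\flat}\to\overline Y_A$, with a polydisc over the tilt. Indeed, choose local \'etale coordinates on $Y$. By Hensel's lemma, lifting a point of $Y$ to $B^\flat_{\leq1}$ is the same as lifting its coordinates.

Finally, an open polydisc is contracted by the scaling action of $\mathbb B$, and $F$ is ball-invariant both over $A$ and over $A^\flat$. This gives the two isomorphisms. For the last assertion, take $A=C^\flat$.
\end{proof}

\begin{proposition}\label{prop:cris} If $A$ admits a continuous map from $\Q_p^\cyc$, there are isomorphisms
\[
H^i_\cris(Y)\otimes_{K_0}A\cong\Ext^i(M(Y)|_A,\OO),
\]
natural in $Y$ and in $A$.
\end{proposition}

\begin{proof} By Theorem~\ref{thm:motive}, Lemma~\ref{lem:tube} and Theorem~\ref{thm:comparison}, we have
\[
\RHom(M(Y)|_A,\OO)=\OO^\fin(\overline Y_A)=\OO^\fin(\tube Y_A)=R\Gamma_\dR(\tube Y_A/A).
\]
As an adic space, $\tube Y_A$ is the base change of Berthelot's tube $\tube Y\subset P_{K_0}$. The de Rham cohomology of $\tube Y$ is by definition the rigid cohomology of $Y$, and this agrees with $H^\ast_\cris(Y)$ by \cite[Proposition 1.9]{Berthelot}.

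It remains to prove base change. Choose a countable cover of $\tube Y$ by rational affinoids, and let $K^\bullet$ be the total \v{C}ech--de Rham complex. Its terms are countable products of Banach spaces. Its cohomology is finite-dimensional, so its differentials are strict by the open mapping theorem. The corresponding complex for $\tube Y_A$ is $K^\bullet\hat\otimes_{K_0}A$. As $K_0$ is discretely valued, the Banach space $A$ is isomorphic to some $c_0(J,K_0)$. Hence $-\hat\otimes_{K_0}A=c_0(J,-)$ preserves strict exact sequences of Fr\'echet spaces, and $H^i(K^\bullet\hat\otimes_{K_0}A)=H^i(K^\bullet)\otimes_{K_0}A$.

These isomorphisms are natural in $A$, and for maps of pairs $(Y,P)$ given by projections between the ambient spaces. Embedding $Y$ into $P\times P'$ by the graph of a map $Y\to Y'\subset P'$, we obtain independence of $P$ and naturality in $Y$.
\end{proof}

\section{$\Q_p$-coefficients}

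\subsection{Period sheaves} Let $R$ be a perfectoid Banach ring of characteristic $p$. For an interval $I=[a,b]\subset(0,\infty)$ with rational endpoints, let $B_I(R)$ be the ring of functions on
\[
\{|p|^b\leq|[\varpi]|\leq|p|^a\neq0\}\subset\mathrm{Spa}\,W(R^\circ),
\]
as in \cite[\S II.1]{FS}. Keeping $\varpi$ fixed, we get a presheaf $\BB_I: R'\mapsto B_I(R')$ on perfectoid $R$-algebras, and Frobenius isomorphisms $\varphi:\BB_I\cong\BB_{I/p}$.

The ring $A_I(R)=B_I(R)\hat\otimes_{\Q_p}\Q_p^\cyc$ is perfectoid \cite[Theorem 5.3.9]{KL}. We give it the spectral norm normalized by $|[\varpi]|=|\varpi|$. Its tilt is an $R$-algebra, and it represents the open subset of $\mathrm{Spa}\,R\times\mathrm{Spd}\,\Q_p^\cyc$ given by the above inequalities \cite[\S II.1]{FS}. In particular,
\[
A_I(R')^\flat=R'\hat\otimes_RA_I(R)^\flat.
\]
By Lemma~\ref{lem:acyclic}, the derived pushforward of $\OO$ from the arc-site of $A_I(R)$ to that of $R$ is therefore $\widetilde\BB_I: R'\mapsto A_I(R')$. So for any complex $N$ over $R$,
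\begin{equation}\label{eq:push}
\RHom(N,\widetilde\BB_I)=\RHom(N|_{A_I(R)},\OO).
\end{equation}

Write $\Gamma=\mathrm{Gal}(\Q_p(\mu_{p^\infty})/\Q_p)$ as the product of a finite group $\Delta$ and a copy of $\Z_p$ with generator $\gamma$. By Tate \cite[\S 3.1]{Tate}, there is a $\Gamma$-stable decomposition of Banach spaces
\[
\Q_p^\cyc=\Q_p\oplus E\oplus E',
\]
where $\gamma-1$ is invertible on $E$ and $\sum_{g\in\Delta}g$ kills $E'$. Thus $\BB_I$ is a direct summand of $\widetilde\BB_I$. In particular, it is an arc-sheaf with no higher cohomology on perfectoid rings. The two other summands contribute no $\Gamma$-invariants to any Ext-group, so
\begin{equation}\label{eq:invariants}
\Ext^i(N,\BB_I)=\Ext^i(N,\widetilde\BB_I)^\Gamma.
\end{equation}

Finally, $X_R$ is obtained from the annulus for $I=[1,p]$ by gluing its two ends along $\varphi$. By \cite[Proposition II.2.5]{FS}, the sequence
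\begin{equation}\label{eq:fundamental}
0\to\Q_p\to\BB_{[1,p]}\xrightarrow{\varphi-1}\BB_{[1,1]}\to0
\end{equation}
is exact for the pro-\'etale topology, and hence for the arc-topology.

\begin{proof}[Proof of Theorem~\ref{thm:introball}] The case of $\OO$ was treated above. For $\Q_p$, we evaluate on a perfectoid Banach ring and tilt, reducing to $\RHom$ over $R$. By Corollary~\ref{cor:dR} and \eqref{eq:push}, the functor $\RHom(-,\widetilde\BB_I)$ inverts $N\to L_{\mathbb B}N$. The same is then true for the summand $\BB_I$, and by \eqref{eq:fundamental} for $\Q_p$.
\end{proof}

\subsection{The realization} From now on we work over $C^\flat$, with $\varpi\in C^\flat$.

\begin{proposition}\label{prop:generators} For $Y$ smooth projective over $k$ and $R$ perfectoid over $C^\flat$, there are isomorphisms
\[
H^i_\cris(Y)\otimes_{K_0}B_I(R)\cong\Ext^i(M(Y)|_R,\BB_I),
\]
natural in $Y$, $R$ and $I$. They identify $\varphi\otimes\varphi$ with the map induced by $\varphi:\BB_I\cong\BB_{I/p}$.
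\end{proposition}

\begin{proof} Apply Proposition~\ref{prop:cris} to $A_I(R)$. By naturality, the resulting isomorphism is $\Gamma$-equivariant. We take invariants, using \eqref{eq:push} and \eqref{eq:invariants}.

For Frobenius, let $R^\varphi$ denote $R$ with its structure map precomposed with the Frobenius of $C^\flat$, and its norm rescaled accordingly. For any sheaf $N$, put $N^\varphi(R)=N(R^\varphi)$. The $p$-th power map $R\to R^\varphi$ is an isomorphism of $C^\flat$-algebras, so it induces a map $F_N: N\to N^\varphi$, natural in $N$. For $N=\widetilde\BB_I$ one has $N^\varphi=\widetilde\BB_{I/p}$, and $F_N$ is $\varphi$ by definition. For $N=Y_{C^\flat}$ it is the relative Frobenius $Y\to Y^{(p)}$. By the universal property of $M(Y)$, the map $F_{M(Y)}$ is thus induced by the relative Frobenius as well.

Now for any $\alpha: M(Y)\to\widetilde\BB_I[i]$, naturality gives
\[
\varphi\circ\alpha=\alpha^\varphi\circ F_{M(Y)}.
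\]
The construction in Proposition~\ref{prop:cris} depends only on the topological ring $A$, the map $k\to A^\flat$ and the variety $Y$. By transport of structure, $\alpha\mapsto\alpha^\varphi$ is therefore the tensor product of the base change map $H^i_\cris(Y)\to H^i_\cris(Y^{(p)})$ with $\varphi$. Composing with pullback along the relative Frobenius gives $\varphi\otimes\varphi$. This proves the claim for $R=C^\flat$, and it follows in general by semilinearity.
\end{proof}

\begin{proposition}\label{prop:perfect} Let $\Lambda$ be one of the sheaves of rings $\BB_I$, or, if $C$ has characteristic $0$, the structure sheaf $\OO$ over $C$. Write $M^\vee_\Lambda=\intHom(M,\Lambda)$. Let $M\in\Deff(C)$ be compact in $\mathcal D_\mot(C)$.
\begin{enumerate}
\item[{\rm (i)}] The complex $M^\vee_\Lambda$ lies in the thick subcategory generated by $\Lambda$.
\item[{\rm (ii)}] For any $N\in\Deff(C)$, one has $N^\vee_\Lambda\otimes_\Lambda M^\vee_\Lambda\cong(N\otimes_\mot M)^\vee_\Lambda$.
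\item[{\rm (iii)}] Let $\Lambda\to\Lambda'$ be a restriction map $\BB_I\to\BB_{I'}$, or the map $\theta:\BB_I\to\OO$ for an annulus containing the point defined by $C$. Then $M^\vee_\Lambda\otimes_\Lambda\Lambda'\cong M^\vee_{\Lambda'}$.
\end{enumerate}
\end{proposition}

\begin{proof} First let $M=M(Y)$. By Propositions~\ref{prop:cris} and~\ref{prop:generators}, a basis of $H^\ast_\cris(Y)$ defines a map $\bigoplus_i\Lambda[-i]^{b_i}\to M^\vee_\Lambda$ which is an isomorphism on every perfectoid ring. This gives (i). These bases are compatible with the maps in (iii), by naturality in $A$. In the case of $\theta$, we use here that $\theta$ extends to $A_I(C^\flat)\to C$ after embedding $\Q_p^\cyc$ into $C$.

Thus (i) and (iii) hold on the thick subcategory $\mathcal G\subset\Deff(C)$ generated by the $M(Y)$. It is stable under tensor products and contains $\Z(1)$. From $Y=\mathbb P^1$, we see that $\Z(1)^\vee_\Lambda$ is free of rank $1$.

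Next, (i) implies (ii). Indeed, we saw in the proof of Theorem~\ref{thm:introball} that $(-)^\vee_\Lambda$ inverts the map $N\otimes M\to N\otimes_\mot M$. Hence
\[
(N\otimes_\mot M)^\vee_\Lambda=\intHom(N,M^\vee_\Lambda).
\]
But $N^\vee_\Lambda\otimes_\Lambda Q\to\intHom(N,Q)$ is an isomorphism for $Q=\Lambda$, and so for all $Q$ in the thick subcategory that it generates.

Finally, $\Deff(C)$ is a full subcategory of $\mathcal D_\mot(C)$, and the $M(Y)(-j)$ are compact generators of the latter \cite[Theorem 7.1, Proposition 10.1]{BM}. So for general $M$, one has $M(j)\in\mathcal G$ for large $j$. Applying (ii) to $\Z(1)$ gives
\[
M(j)^\vee_\Lambda\cong M^\vee_\Lambda\otimes_\Lambda(\Z(1)^\vee_\Lambda)^{\otimes j},
\]
compatibly with change of $\Lambda$. Therefore (i) and (iii) pass from $M(j)$ to $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intromain}] Let $M$ be effective and compact in $\mathcal D_\mot(C)$. By Proposition~\ref{prop:perfect}, the complex
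\[
\HH_I(M)=\RHom(M,\BB_I)
\]
is perfect over $B_I=B_I(C^\flat)$. Its formation is symmetric monoidal in $M$ and commutes with shrinking $I$, and
\[
\RHom(M|_R,\BB_I)=\HH_I(M)\otimes_{B_I}B_I(R).
\]
The isomorphisms $\varphi:\BB_I\cong\BB_{I/p}$ make this system $\varphi$-equivariant, so it defines a perfect complex $\HH(M)$ on $X$. Part (iii) is Proposition~\ref{prop:generators}. In particular $\HH(\Z(1))\cong\OO_X(-1)$ is invertible. As $\mathcal D_\mot(C)^\omega$ is obtained from its effective objects by inverting $\Z(1)$, the functor $\HH$ extends to it.

By \eqref{eq:fundamental}, the complex $\RHom(M|_R,\Q_p)$ is the fibre of
\[
\varphi-1:\HH_{[1,p]}(M)\otimes_{B_{[1,p]}}B_{[1,p]}(R)\to\HH_{[1,1]}(M)\otimes_{B_{[1,1]}}B_{[1,1]}(R).
\]
This fibre is $R\Gamma(X_R,\HH(M))$, proving (i). Part (ii) follows from Proposition~\ref{prop:perfect} (iii) for $\theta$, and Theorem~\ref{thm:introdR}. The motive of a smooth proper space is dualizable, hence compact, by \cite[Corollary 9.6, Proposition 10.1]{BM}.
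\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:introcris}] The pushforward is $\intHom(\Z[\overline Y],\Q_p)$. By Theorem~\ref{thm:introball} and Lemma~\ref{lem:tube}, it agrees with $\intHom(M(Y),\Q_p)$. Now apply Theorem~\ref{thm:intromain}, and recall that vector bundles on $X$ have cohomology only in degrees $0$ and $1$.
\end{proof}

\begin{remark} For $\ell\neq p$, the sheaves $\Z/\ell^n$ are themselves motives \cite[Proposition 5.9]{BM}. Hence $\RHom(M,\Q_\ell/\Z_\ell)$ is torsion for compact $M$, and
\[
\RHom(M,\Q_\ell)=\RHom(M,\Z_\ell)[\tfrac1\ell]
\]
is the usual $\ell$-adic realization. At $p$ this argument breaks down, because $\Z/p^n$ is not a motive, and $M$ need not be compact among all finitary sheaves.
\end{remark}

\section{Abelian varieties}

In this final section $C$ has characteristic $0$, and we prove Theorem~\ref{thm:introriemann}. Let $G$ be an abelian variety over $C$. By Raynaud uniformization \cite{BL}, we can write $G=\widetilde G/\Z^r$, where $\widetilde G$ is an extension of an abelian variety $J$ with good reduction by $\mathbb G_m^r$. Let $H\subset G$ be the generic fibre of the formal group of the semi-abelian formal model. It is an open subgroup, and as a space it is an open polydisc.

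A small open subgroup $H_0\subset H$ is identified by the logarithm with an additive polydisc in $\Lie G$, and the sheaf $H/H_0$ is $p$-power torsion. Thus $H[\tfrac1p]=\Lie G\otimes_C\OO$, and we get a functorial exact sequence
\begin{equation}\label{eq:extension}
0\to\Lie G\otimes_C\OO\to G[\tfrac1p]\to(G/H)[\tfrac1p]\to0.
\end{equation}

\begin{definition} We put $h_1(G)=(G/H)[\tfrac1p][-1]$.
\end{definition}

\begin{lemma} The complex $h_1(G)$ is an effective motive.
\end{lemma}

\begin{proof} The sheaf $G/H$ is the quotient by $\Z^r$ of an extension of $\overline{J_k}$ by $\overline{\mathbb G}_m^r$. Here $J_k$ is the reduction of $J$, and $\overline{\mathbb G}_m=\mathbb G_m/(1+\OO_{<1})$ is a motive by \cite[Theorem 5.16]{BM}. It remains to prove that the finitary sheaves $\Z[\tfrac1p]$ and $\overline{J_k}[\tfrac1p]$ are ball-invariant. They differ from their rationalizations by constant torsion sheaves of order prime to $p$, which are motives. So we may tensor with $\Q$.

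There is then no higher Galois cohomology. By \cite[Propositions 4.15, 4.16]{BM}, the cohomology of $C'\langle T\rangle_1$ is that of a sheaf on the tree $\mathcal M(C'\langle T\rangle_1)$, and it suffices to see that this sheaf is constant. For $\Q$ this is clear. For $\overline{J_k}\otimes\Q$, the stalk at $x$ is the rationalized group of points of $J_k$ in the perfection of the residue field of $K(x)$. That residue field is $k'$ or $k'(t)$, where $k'$ is the residue field of $C'$. As an abelian variety contains no rational curves, all stalks are $J_k(k')\otimes\Q$.
\end{proof}

\begin{lemma}\label{lem:H1} One has $\Ext^1(G/H,\OO)=H^1_\dR(G)$. Up to sign, the class of \eqref{eq:extension} is the inclusion $(\Lie G)^\ast\subset H^1_\dR(G)$ of the invariant differentials.
\end{lemma}

\begin{proof} Put $Q=G/H$. The sheaf $Q^s$ is finitary, and $G^s\to Q^s$ is a torsor under a group whose underlying space is an open polydisc. So Theorems~\ref{thm:comparison} and~\ref{thm:motive} give $H^j(Q^s,\OO)=H^j_\dR(G^s)$.

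Consider the spectral sequence for $\Ext^\ast(Q,\OO)$ coming from the functorial Breen--Deligne resolution $\cdots\to\Z[Q^2]\to\Z[Q]\to Q$, see \cite[Theorem 4.5]{Condensed}. As $G$ is connected, the row $j=0$ is the same as for the zero group, so it is exact. Hence $\Ext^1(Q,\OO)$ is the group of primitive classes in $H^1_\dR(G)$, and this is the whole group.

Let $\omega\in(\Lie G)^\ast$ and put $f=\omega\circ\log: H\to\OO$. The pushout of \eqref{eq:extension} along $\omega$ gives the $\OO$-torsor on $Q$ with \v{C}ech cocycle $f(x_1-x_0)$ for the cover $G\to Q$. We have
\[
d\big(f(x_1-x_0)\big)=\mathrm{pr}_1^\ast\omega-\mathrm{pr}_0^\ast\omega.
\]
So, with the appropriate sign, $f(x_1-x_0)$ and $\omega$ form a cocycle in $\AS_G(\Omega^\bullet)$. By Remark~\ref{rem:cech}, the class of the torsor is $\pm\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:introriemann}] Only the statement about homomorphisms remains. A homomorphism $g: G\to G'$ induces a map of the sequences \eqref{eq:extension}, so it respects the Hodge filtrations. If $h_1(g)=0$, then by quasicompactness some $p^ng$ lands in the polydisc $H'\subset G'$. As $G$ is proper and connected, this forces $p^ng=0$.

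Conversely, suppose that $u: h_1(G)\to h_1(G')$ respects the Hodge filtrations. Then it induces a linear map $\Lie G\to\Lie G'$. By Lemma~\ref{lem:H1}, the pushout of the extension \eqref{eq:extension} for $G$ along this map is isomorphic to the pullback along $u$ of the extension for $G'$. So $u$ lifts to a homomorphism $G[\tfrac1p]\to G'[\tfrac1p]$. The arc-sheaves $G$ and $G\times G$ are quasicompact and quasiseparated. Hence, after multiplication by a power of $p$, this lift comes from a homomorphism of arc-sheaves $G\to G'$. Such a map is a map of the associated diamonds \cite[\S 12]{BM}. It is therefore analytic by \cite[Proposition 10.2.3]{Berkeley}, and algebraic by GAGA.
\end{proof}

\end{document}
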